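\documentclass[11pt]{article}
\usepackage[letterpaper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\nn}{\nabla\bar\nabla}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}

\title{Global-in-time solutions to the Calabi flow on a K\"ahler surface\\ with cone singularities along a normal crossing divisor}
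\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Calabi flow for K\"ahler metrics with cone singularities along a simple normal crossing divisor. In any dimension, we construct a unique local-in-time solution which starts from a given H\"older continuous cone metric and keeps its cone angles. We then prove that on a compact K\"ahler surface this solution exists for all time. Thus Chen's long-time existence conjecture holds for cone metrics in complex dimension two. All cone angles in $(0,2\pi)$ are allowed, and the initial metric need not be symmetric or close to an equilibrium.
\end{abstract}

\section{Introduction}\label{SI}

We consider the Calabi flow on a compact connected K\"ahler manifold $X$ of complex dimension $n$, for metrics which are singular along a simple normal crossing divisor $D=\sum_jD_j$. Given $\beta_j\in(0,1)$, we look for K\"ahler metrics $\omega(t)$ on $X^\circ=X\setminus D$ such that
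\begin{gather}
\partial_t\omega=\ddb S(\omega)\quad\text{on }X^\circ,\label{E1}\\
\omega(t)\text{ has cone angle }2\pi\beta_j\text{ along }D_j.\label{E2}
\end{gather}
Here $S$ is the scalar curvature. The condition \eqref{E2}, which is made precise in Section~\ref{SF}, plays the role of a boundary condition. The stationary solutions are the cone metrics of constant scalar curvature.

Our aim is to solve this problem for arbitrary angles and arbitrary initial metrics. We obtain two results.
\begin{enumerate}
\item[(i)] (Local solvability) For every $n$, each H\"older continuous cone metric is the initial value of a unique maximal solution. At positive times the solution is smooth on $X^\circ$ and has bounded Ricci curvature.
\item[(ii)] (Global existence) If $n=2$, this solution exists for all $t>0$.
\end{enumerate}

For $D=\emptyset$, the flow was introduced by E.~Calabi \cite{Ca}. Local solvability is due to X.~Chen and W.~He \cite{CH08}, and to W.~He and Y.~Zeng \cite{HZ} for continuous metrics. Chen conjectured that the flow always exists for all time, as P.~Chru\'sciel \cite{Chr} had shown for $n=1$. The conjecture fails on $\mathbb{CP}^{10}$ \cite{OA}, while X.~Chen, H.~Li, B.~Wang and K.~Zheng \cite{CLWZ} have very recently proved it for $n=2$. Their theorem is the case $D=\emptyset$ of (ii).

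For cone metrics, the second order Schauder theory was developed by S.~Donaldson \cite{Do}, B.~Guo and J.~Song \cite{GS}, and M.~de~Borbon and G.~Edwards \cite{BE}. Its parabolic version yields the conical K\"ahler--Ricci flow \cite{CW15}, \cite{GS}. The stationary fourth order problem is studied in \cite{KZ}, \cite{Zh}, \cite{LWZ}. For the evolution problem, R.~Berman, T.~Darvas and C.~H.~Lu \cite{BDL} constructed a weak twisted Calabi flow, extending work of J.~Streets \cite{St}. Their solution is a curve of finite energy potentials, and the construction does not show that these are cone metrics. Apart from the orbifold angles $2\pi/m$, we know of no earlier solution of \eqref{E1}, \eqref{E2} for general data when $n\ge2$, even for a short time.

Let us describe the method. The curvature tensor of a cone metric is in general unbounded. If $\beta_j>1/2$, even a harmonic function may have an unbounded real Hessian. We therefore regard \eqref{E1} as a system of two second order equations, for the increment $u$ of the potential and the logarithm $F$ of the volume density. With $L=-\Delta_{\omega(0)}$ it reads
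\[
F+Lu=q,\qquad u_t=LF+g,
\]
where $q$ and $g$ contain the nonlinear remainders. Although $F$ lies in the domain of $L$, the functions $Lu$ and $q$ need not. So we never form $Lq$, and write
\[
u(t)=\int_0^tLe^{-(t-s)L^2}q(s)\,ds+\int_0^te^{-(t-s)L^2}g(s)\,ds .
\]
H\"older continuity of $q$ in time, of order larger than $1/2$, replaces its two missing derivatives in space. Y.~Giga and S.~Katayama \cite{GK} likewise leave the remainder under the outer operator in Duhamel's formula, in order to treat a no-flux condition for surface diffusion. We also use H\"older norms scaled on the intervals $[t/2,t]$ as they do; see \cite{HZ} for related norms.

The a priori estimates for (ii) follow the scheme of \cite{CLWZ}. The following ideas belong to that paper: weighted volumes bound the density; comparison with weak geodesics and a variational approximation of the velocity give logarithmic moments of $S^2$; and a level set iteration bounds the metric. Their results concern smooth metrics, so we prove every estimate that we need. Our arguments never involve the full curvature tensor of a cone metric. In particular, the trace estimate is carried out on flat local models. Moreover, the proof in \cite{CLWZ} ends with an extension theorem or a bubbling analysis for smooth metrics. We replace this step by a second iteration, which bounds $S$ in $L^r$ for some $r>2$, and by an Evans--Krylov estimate which is valid at the crossings of $D$.

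Section~\ref{SF} contains the function spaces and the main results. Sections~\ref{SE}, \ref{SL} and~\ref{SN} treat the integral equation, its linear part and its nonlinear part. In Sections~\ref{SV}, \ref{SS} and~\ref{SM} we estimate the potential, the scalar curvature and the metric when $n=2$. Section~\ref{SP} completes the proofs. Appendix~\ref{SA} justifies integration by parts, and Appendix~\ref{SB} collects what we use from pluripotential theory.

\section{Function spaces and main results}\label{SF}

Let $\omega_X$ be a smooth K\"ahler form. After scaling we may assume $\int_X\omega_X^n=1$. A chart is called adapted if $D=\{z_1\cdots z_p=0\}$ in it, where $p=0$ is allowed. In such a chart $\beta_j$ denotes the parameter of $\{z_j=0\}$ for $j\le p$, and $\beta_j=1$ for $j>p$. The holomorphic forms
\[
\xi_j=d(z_j^{\beta_j})
\]
are defined up to constant factors of modulus one, and $\sum_ji\xi_j\wedge\bar\xi_j$ is the flat model metric. We patch finitely many models into a Hermitian metric $\omega_\beta$ on $X^\circ$.

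We recall the spaces of \cite{Do}, \cite{GS}. All spatial H\"older exponents lie in $(0,\alpha_*)$, where $\alpha_*$ is the minimum of $1$ and the numbers $1/\beta_j-1$ over the components of $D$. The space $C^\alpha$ is defined by the distance of $\omega_\beta$. Put $e_j=\beta_j|z_j|^{\beta_j}dz_j/z_j$ for $j\le p$ and $e_j=dz_j$ for $j>p$. A real $(1,1)$-form is of class $C^\alpha$ if its coefficient of $e_j\wedge\bar e_l$ belongs to $C^\alpha$, and vanishes on $\{z_j=0\}$ when $j\le p$ and $l\ne j$. The space $C^{2,\alpha}$ consists of the Lipschitz functions $u\in C^2(X^\circ)$ with $\ddb u\in C^\alpha$. Its norm is $\|u\|_{\rm Lip}+\|\ddb u\|_{C^\alpha}$. Smooth functions and forms on $X$ belong to these spaces. We set
\[
\omega_\vp=\omega_X+\ddb\vp,\qquad
\cH^\alpha=\{\vp\in C^{2,\alpha}\mid \omega_\vp\ge c\,\omega_\beta\text{ for some }c>0\}.
\]
If $s_j$ are defining sections of $D_j$, with smooth Hermitian norms, then $c\sum_j|s_j|^{2\beta_j}\in\cH^\alpha$ for small $c>0$.

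Let $\Omega$ be the probability measure proportional to $\prod_j|s_j|^{2\beta_j-2}\omega_X^n$. Its Ricci form on $X^\circ$ extends to a smooth closed form $\theta$ on $X$. For $\vp\in\cH^\alpha$ we write $\Delta_\vp=\tr_{\omega_\vp}\ddb$ and
\[
F=\log(\omega_\vp^n/\Omega)\in C^\alpha,\qquad \Ric=\theta-\ddb F,\qquad S=\tr_{\omega_\vp}\Ric .
\]
With $\bar S=n\int_X\theta\wedge\omega_X^{n-1}$, our problem is
\begin{equation}\label{EC}
\omega_\vp^n=e^F\Omega,\qquad \vp_t=\tr_{\omega_\vp}(\theta-\ddb F)-\bar S,\qquad \vp(0)=\vp_0.
\end{equation}
We call $\vp$ a solution on $[0,T)$ if \eqref{EC} holds and, for each $T'<T$, there is an exponent $\alpha$ such that
\[
\vp\in C([0,T'];\cH^\alpha)\cap C^1((0,T'];C^{2,\alpha}),\qquad F\in C((0,T'];C^{2,\alpha}).
\]

For a Banach space $Y$, $a\in\mathbb R$ and $\mu\in(0,1)$, let $Z_a^\mu(Y)$ be the space of $v:(0,T]\to Y$ with finite norm
\[
\|v\|_{Z_a^\mu(Y)}=\sup_{0<t\le T}t^{-a}\Big(\|v(t)\|_Y+t^\mu\sup_{t/2\le s<s'\le t}\frac{\|v(s')-v(s)\|_Y}{(s'-s)^\mu}\Big).
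\]

Our first theorem holds in every dimension.

\begin{thm}\label{TL}
Let $\vp_0\in\cH^\alpha$ for some $\alpha$. Then \eqref{EC} has a unique maximal solution $\vp$, defined on $[0,T)$ with $0<T\le\infty$. It has the following properties.
\begin{enumerate}
\item[\rm(i)] It is smooth on $X^\circ\times(0,T)$. On each compact subinterval of $(0,T)$, both $\vp$ and $F$ are smooth curves in $C^{2,\gamma}$ for some $\gamma$.
\item[\rm(ii)] The Calabi energy $\cC(t)=\int_X(S-\bar S)^2\omega_\vp^n$ is nonincreasing on $(0,T)$.
\item[\rm(iii)] If there are $\gamma$ and $\Lambda$ such that $\|\vp(t)\|_{C^{2,\gamma}}\le\Lambda$ and $\omega_{\vp(t)}\ge\Lambda^{-1}\omega_\beta$ for all $t$ near $T$, then $T=\infty$.
\end{enumerate}
\end{thm}

\begin{thm}\label{TG}
If $n=2$, then $T=\infty$ for every $\vp_0$ as in Theorem~\ref{TL}.
\end{thm}

\begin{remark}
Some restriction on $n$ is necessary. The product of the flow in \cite{OA} with a cone metric of constant curvature on a Riemann surface becomes singular in finite time. We do not discuss the behavior as $t\to\infty$.
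\end{remark}

\section{Integral equations}\label{SE}

Fix $\vp_0\in\cH^\alpha$, and put $\omega=\omega_{\vp_0}$ and $F_0=\log(\omega^n/\Omega)$. Let $L=-\Delta_\omega$ be the nonnegative self-adjoint operator on $L^2(\omega^n)$ with form domain $W^{1,2}$. For $u=\vp-\vp_0$ we set
\[
Q(u)=\log\frac{(\omega+\ddb u)^n}{\omega^n}+Lu,\qquad
\mathcal N(u,F)=\tr_{\omega+\ddb u}(\theta-\ddb F)-\bar S-LF .
\]
Then \eqref{EC} becomes
\begin{equation}\label{ELin}
F+Lu=q,\qquad u_t=LF+g,\qquad u(0)=0,
\end{equation}
with $q=F_0+Q(u)$ and $g=\mathcal N(u,F)$. We write $K_k(t)=L^ke^{-tL^2}$ and $(K*v)(t)=\int_0^tK(t-s)v(s)\,ds$.

\begin{lem}\label{LRep}
Let $q\in C([0,T];L^2)$, and let $g\in C((0,T];L^2)$ be integrable. Then \eqref{ELin} has at most one solution with $u\in C([0,T];L^2)\cap C^1((0,T];L^2)$. If $K_0*q$, $K_1*q$ and $K_0*g$ are $C^1$ on $(0,T]$, then a solution is
\begin{equation}\label{ERep}
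u=K_1*q+K_0*g,\qquad F=(K_0*q)'-K_1*g .
\end{equation}
\end{lem}

\begin{proof}
On the range of a spectral projection $1_{[0,N]}(L)$, the system is the ordinary differential equation $u_t+L^2u=Lq+g$, and \eqref{ERep} is Duhamel's formula. We let $N\to\infty$ and use that $L$ is closed.
\end{proof}

\section{Linear estimates}\label{SL}

Assume $\Lambda^{-1}\omega_\beta\le\omega\le\Lambda\omega_\beta$. We use two known facts. The first is the Schauder estimate \cite{Do}, \cite[Theorem 1.2]{GS}, \cite{BE}; see also \cite[Theorem 2.6]{BS}. If $u\in W^{1,2}$ and $Lu\in C^\alpha$, then $u\in C^{2,\alpha}$ and
\begin{equation}\label{ESch}
\|u\|_{C^{2,\alpha}}\le C(\|Lu\|_{C^\alpha}+\|u\|_{L^\infty}).
\end{equation}
This estimate is stable under small $C^\alpha$ perturbations of $\omega$. By compactness, $C$ is uniform when $\Lambda$ is fixed and $\vp_0$ ranges over a bounded subset of $C^{2,\alpha'}$ with $\alpha'>\alpha$.

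Secondly, $\omega$ is uniformly equivalent to the Euclidean metric in the coordinates $\zeta_j=|z_j|^{\beta_j-1}z_j$. Hence the doubling and Poincar\'e inequalities hold. The kernel of $P_s=e^{-sL}$ is therefore H\"older continuous, and it satisfies Gaussian bounds together with its time derivative \cite{Stu}. Since $P_s1=1$, there is $\alpha_0=\alpha_0(\Lambda)\in(0,\alpha_*)$ such that
\begin{equation}\label{EHeat}
\|P_sg\|_{C^\gamma}\le Cs^{-\gamma/2}\|g\|_{L^\infty},\qquad
\|LP_sg\|_{L^\infty}\le Cs^{\gamma/2-1}\|g\|_{C^\gamma}
\end{equation}
for $0<s\le1$ and $0\le\gamma\le\alpha_0$. The Gaussian bounds also give $\|e^{-zL}\|_{L^\infty\to L^\infty}\le C(|z|/\re z)^N$ for $\re z>0$ and some $N$ \cite{CCO}.

From now on $0<\alpha<\alpha'\le\alpha_0$, $\sigma=(\alpha'-\alpha)/4$, and $T\le1$.

\begin{lem}\label{LK}
We have $\|K_k(t)g\|_{C^\alpha}\le C_kt^{-k/2}\|g\|_{C^\alpha}$ for $k\ge0$ and $t>0$. For $k\ge1$ and $t\le1$ we also have $\|K_k(t)g\|_{C^\alpha}\le C_kt^{\sigma-k/2}\|g\|_{C^{\alpha'}}$.
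\end{lem}

\begin{proof}
The norm of $C^\alpha$ is equivalent to
\[
\|g\|_*=\|g\|_{L^\infty}+\sup_{0<s\le1}s^{1-\alpha/2}\|LP_sg\|_{L^\infty}.
\]
One inequality is in \eqref{EHeat}. For the other, write $g=P_1g+\int_0^1LP_sg\,ds$. At two points of distance $r$, the values of $LP_sg=P_{s/2}LP_{s/2}g$ differ by at most $C\|g\|_*s^{\alpha/2-1}\min\{1,(r/\sqrt s)^{\alpha'}\}$. This integrates to $C\|g\|_*r^\alpha$.

Let $m(\lambda)=\lambda^ke^{c\lambda-\lambda^2}$. Then $m(sL)=\int_{\mathbb R}\hat m(y)e^{-(1-iy)sL}dy$ with a Schwartz function $\hat m$. Thus $m(sL)$ is bounded on $L^\infty$ uniformly in $s>0$. It commutes with $LP_{s'}$, so it is uniformly bounded on $C^\alpha$ as well. Taking $c=0$ and $s=\sqrt t$ gives the first assertion. For the second, we factor $LP_s$ out of $K_k(t)$, take $c=1$, and use $\|LP_sg\|_{C^\alpha}\le Cs^{2\sigma-1}\|g\|_{C^{\alpha'}}$, which follows from \eqref{EHeat}.
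\end{proof}

The next lemma is a variant of the usual H\"older estimate for analytic semigroups.

\begin{lem}\label{LC}
Let $H(t)$, $t>0$, be a $C^2$ family of operators on $Y$ with $\|H^{(j)}(t)\|\le Ct^{m-j}$ for $j=0,1,2$. Let $a>-1$ and $\mu,\mu+m\in(0,1)$. Then $v\mapsto(H*v)'$ is bounded from $Z_a^\mu(Y)$ to $Z_{a+m}^{\mu+m}(Y)$, uniformly in $T$.
\end{lem}

\begin{proof}
Let $v$ have norm one and fix $t_0\le T$. With a cutoff we split $v=v_1+v_2$, where $v_1=0$ for $t\ge t_0/4$ and $v_2=0$ for $t\le t_0/8$. On $[t_0/2,t_0]$ we have $\|(H*v_1)^{(j)}\|\le Ct_0^{a+m+1-j}$ for $j=1,2$, which suffices for $v_1$.

The function $v_2$ has $\mu$-H\"older constant $b\le Ct_0^{a-\mu}$ on $(-\infty,t_0]$. For every $\rho>0$, the derivative $w=(H*v_2)'$ is
\[
w(t)=\int_0^\rho H'(r)\big(v_2(t-r)-v_2(t)\big)dr+H(\rho)v_2(t)+\int_\rho^\infty H'(r)v_2(t-r)\,dr .
\]
This follows by integration by parts if $v_2$ is smooth, and by mollification in general. Taking $\rho=t_0$ gives $\|w\|\le Ct_0^{a+m}$. Next take $\rho=h$ for $w(t)$ and $\rho=2h$ for $w(t+h)$. The first integrals are $O(bh^{\mu+m})$. The remaining terms contribute
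\[
H(2h)\big(v_2(t+h)-v_2(t)\big)+\int_h^\infty\big(H'(r+h)-H'(r)\big)\big(v_2(t-r)-v_2(t)\big)dr
\]
to $w(t+h)-w(t)$. This is also $O(bh^{\mu+m})$, since $\mu+m<1$.
\end{proof}

We put
\[
\mathcal X=Z_\sigma^{3/4}(C^{2,\alpha})\times Z_{\sigma-1/2}^{1/4}(C^{2,\alpha}),\qquad
\mathcal Y=Z_\sigma^{3/4}(C^{\alpha})\times Z_{\sigma-1/2}^{1/4}(C^{\alpha}).
\]

\begin{prop}\label{PLin}
If $F_0\in C^{\alpha'}$ and $(q-F_0,g)\in\mathcal Y$, then \eqref{ERep} solves \eqref{ELin}, and
\[
\|(u,F)\|_{\mathcal X}\le C_0\big(\|F_0\|_{C^{\alpha'}}+\|(q-F_0,g)\|_{\mathcal Y}\big)
\]
with $C_0$ independent of $T$.
\end{prop}

\begin{proof}
Since $K_k'=-K_{k+2}$, Lemma~\ref{LC} applies on $C^\alpha$ to $H=\int_0^tK_1$, $K_0$ and $K_1$, with $m=1/2$, $0$ and $-1/2$. It bounds the contributions of $q-F_0$ and $g$ to
\[
Lu=q-(K_0*q)'+K_1*g\ \text{ in }Z_\sigma^{3/4}(C^\alpha),\qquad
u_t=(K_1*q)'+(K_0*g)'\ \text{ in }Z_{\sigma-1/2}^{1/4}(C^\alpha).
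\]
The contributions of $F_0$ are $\int_0^tK_2F_0$ and $K_1(t)F_0$. They are bounded in the same spaces by the second part of Lemma~\ref{LK}. We conclude by $u=\int_0^tu_t$, $F=q-Lu$, $LF=u_t-g$ and \eqref{ESch}.
\end{proof}

\section{Estimates of nonlinear terms}\label{SN}

\begin{prop}\label{PEx}
Let $\vp_0\in\cH^\alpha$, $\Lambda^{-1}\omega_\beta\le\omega_{\vp_0}\le\Lambda\omega_\beta$ and $F_0\in C^{\alpha'}$, where $\alpha<\alpha'\le\alpha_0(\Lambda)$. Then \eqref{EC} has a solution with exponent $\alpha$ on some interval $[0,T_0]$. The curves $\vp$ and $F$ are smooth in $C^{2,\alpha}$ for $t>0$, and
\begin{equation}\label{ERic}
\|\Ric(t)\|_{L^\infty}\le Ct^{\sigma-1/2}.
\end{equation}
For fixed $\Lambda$, the constants $T_0$ and $C$ are uniform for $\vp_0$ in a bounded subset of $C^{2,\alpha'}$.
\end{prop}

\begin{proof}
Near $u=0$, the map $Q:C^{2,\alpha}\to C^\alpha$ is a convergent series of bounded multilinear maps of degree at least two. Similarly $\mathcal N(u,F)=\mathcal N_0(u)+\mathcal N_1(u)F$, where $\mathcal N_0$ and $\mathcal N_1$ are convergent series and $\mathcal N_1(0)=0$. A bounded bilinear map sends $Z_a^\mu\times Z_b^\mu$ to $Z_{a+b}^\mu$, and $\|u\|_{Z_0^\mu}\le T^\sigma\|u\|_{Z_\sigma^\mu}$.

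Put $R=C_0\|F_0\|_{C^{\alpha'}}+1$. For small $T$ it follows that $(Q,\mathcal N)$ is a smooth map from the ball of radius $2R$ in $\mathcal X$ to $\mathcal Y$, with norm and Lipschitz constant at most $C_RT^\sigma$. By Proposition~\ref{PLin}, the equation \eqref{ERep} is a fixed point problem for a contraction of this ball. Its fixed point $(u,F)$ has norm at most $R$. This gives \eqref{EC} and \eqref{ERic}.

For regularity in time we use Angenent's parameter trick \cite{An}. Replace $\mathcal N$ by $\lambda\mathcal N+(\lambda-1)LF$. For $\lambda$ near $1$ we still have a contraction on $(0,T/2]$, and its fixed point depends smoothly on $\lambda$. By Lemma~\ref{LRep} this fixed point is $(u(\lambda t),F(\lambda t))$. Hence $u$ and $F$ are smooth in $t\in(0,T/2]$.
\end{proof}

\begin{prop}\label{PUn}
Two solutions of \eqref{EC} with the same initial value coincide.
\end{prop}

\begin{proof}
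By continuity it suffices to prove this for small $t$. Let $w=\vp_1-\vp_2$, and take all norms with respect to $\omega_1=\omega_{\vp_1}$. For $t>0$ both potentials are $C^4$ on $X^\circ$, so \eqref{EA1} gives $N:=\|\Delta_1w\|_{L^2}=\|\ddb w\|_{L^2}$. We have
\[
w_t=-\Delta_1(F_1-F_2)+(\tr_{\omega_1}-\tr_{\omega_2})\Ric_2,\qquad F_1-F_2=\Delta_1w+O(|\ddb w|^2).
\]
Moreover, $\partial_t\omega_1^n=\Delta_1S_1\,\omega_1^n$ and $\|\Delta_1(w^2)\|_{L^1}\le4\|w\|_{L^2}N$. Put $b=\|\Ric_1\|_{L^\infty}+\|\Ric_2\|_{L^\infty}$. As long as $|\ddb w|$ is small,
\[
\frac{d}{dt}\|w\|_{L^2}^2\le-N^2+Cb\|w\|_{L^2}N\le Cb^2\|w\|_{L^2}^2 .
\]
Thus uniqueness holds whenever $b^2$ is integrable near the initial time.

An arbitrary solution, restarted at a small time $s>0$, has bounded Ricci curvature. It therefore agrees with the solution of Proposition~\ref{PEx} issuing from $\vp(s)$. Hence $\|\Ric(t)\|_{L^\infty}\le C(t-s)^{\sigma-1/2}$, with constants independent of $s$. Letting $s\to0$ shows that $b^2$ is always integrable.
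\end{proof}

\section{Estimates of the potential}\label{SV}

In Sections~\ref{SV}--\ref{SM} we assume that $n=2$ and that $\vp$ is a solution on $[0,T)$ with $T<\infty$. We suppose that it has the regularity in Theorem~\ref{TL}(i) up to $t=0$. Constants may depend on the solution and on $T$, but not on $t$. We write
\[
f=\vp_t=S-\bar S,\qquad \nu=\omega_\vp^2,\qquad \tau=\tr_{\omega_\vp}\omega_X .
\]
Derivatives, integrals and norms refer to $\omega_{\vp(t)}$, and $\|\cdot\|$ is the $L^2$ norm. The tensors $\cD v=(v_{ij})$ and $\nn v=(v_{i\bar j})$ are the two parts of the Hessian $\nabla^2v$. By Appendix~\ref{SA} and \eqref{EDar},
\begin{equation}\label{EBas}
\cC'=-2\|\cD f\|^2,\qquad \|f\|+\|\Ric\|\le C,\qquad d(\vp(s),\vp(t))\le\int_s^t\cC^{1/2},
\end{equation}
where $d$ is the Mabuchi distance. By \eqref{EDar} again, $\vp$ is bounded in $L^2(\omega_X^2)$. Hence $|\sup_X\vp|\le C$.

\begin{prop}\label{PVol}
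We have $\int e^{F/4}\le C$ and $|\vp|\le C$. The density $\nu/\omega_X^2$ is bounded in $L^{p_0}(\omega_X^2)$ for some $p_0>1$.
\end{prop}

\begin{proof}
\emph{Step 1.} We derive the inequality of \cite[Lemma 3.2.1]{CLWZ} for cone metrics. Let $A>0$ and $b\in C^\infty(X)$ satisfy $P:=\theta+A\omega_X+\ddb b\ge0$. Put
\[
G=F-A\vp+b,\qquad \cT(G)=\cD G+\tfrac14\partial G\otimes\partial G,\qquad \langle u\rangle=\int ue^{G/4}.
\]
Then $\Ric=P-A\omega_\vp-\ddb G$. Let $p=|\nabla G|^2$, $h=G_{i\bar j}G_{\bar i}G_j$, $q=\re G_{ij}G_{\bar i}G_{\bar j}$ and $I=\langle(\Delta G)^2+\frac14p\Delta G\rangle$. We integrate \eqref{EA1} and \eqref{EA2} against $e^{G/4}$, and we integrate $\dv(e^{G/4}p\nabla G)$. This gives
\begin{gather*}
I=\langle|\nn G|^2+\tfrac14h\rangle,\qquad
I=\langle|\cD G|^2+\tfrac14q-h+P(\nabla G,\nabla G)-Ap\rangle,\\
0=\langle\tfrac14p^2+p\Delta G+h+q\rangle .
\end{gather*}
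Add these with the factors $1,\frac13,\frac1{12}$, and subtract one third of the definition of $I$. The result is
\[
I=\big\langle|\nn G|^2-\tfrac13(\Delta G)^2+\tfrac13|\cT(G)|^2+\tfrac13P(\nabla G,\nabla G)-\tfrac A3p\big\rangle .
\]
On the other hand, $f=-\Delta G+\tr P-2A-\bar S$. Since $P$ is closed, $\int\tr P\,\Delta u=\int P\cdot\nn u$ for $u=e^{G/4}$. Therefore
\[
\frac d{dt}\langle1\rangle=\big\langle\tfrac54\Delta f-\tfrac A4f\big\rangle
=\tfrac5{16}\Big(-I+\big\langle P\cdot\nn G+\tfrac14P(\nabla G,\nabla G)\big\rangle\Big)-\tfrac A4\langle f\rangle .
\]
Using $(\Delta G)^2\le2|\nn G|^2$, $\langle p\rangle=-4\langle\Delta G\rangle$ and $P\ge0$, we get
\begin{equation}\label{EW}
\frac d{dt}\langle1\rangle\le-c\langle|\cT(G)|^2\rangle+C\langle|P|^2\rangle+C_A\langle1\rangle,
\end{equation}
where $c,C>0$ are absolute constants.

\emph{Step 2.} We absorb $|P|^2$ by summing over several weights. By compactness there is $\delta>0$ such that every $x\in X$ has a coordinate ball $U_x$ on which $\omega_X=\ddb\rho_x$, with $\rho_x(x)=0$ and $\rho_x\ge5\delta$ near $\partial U_x$. Finitely many of the sets $V_x=\{\rho_x<\delta/2\}$ cover $X$. For these $x$, write $\theta=\ddb\eta_x$ on $U_x$ with $\eta_x$ smooth up to the boundary. Let $\ell$ run through $0,\pm\kappa\re z_1,\pm\kappa\re z_2$, where $\kappa>0$ is so small that $|\ell|\le\delta/4$.

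Take a smooth convex function $m$ with $m(s)=s$ for $s\ge-2\delta$ which is constant for $s\le-3\delta$. For large $A$ we define
\[
b_{x,\ell}=A\,m(\ell-\rho_x-\eta_x/A),
\]
extended by a constant to $X$. The associated form satisfies $0\le P_{x,\ell}\le CA\omega_X$, and it vanishes wherever $b_{x,\ell}>-2A\delta$. On $V_x$ we have $b_{x,\ell}=b_{x,0}+A\ell\ge-A\delta$, so that
\[
\cT(G_{x,\ell})+\cT(G_{x,-\ell})-2\cT(G_{x,0})=\tfrac12A^2\partial\ell\otimes\partial\ell .
\]
Hence $\tau^2\le CA^{-4}\sum_\ell|\cT(G_{x,\ell})|^2$ on $V_x$. At a point of $V_x$, these five functions $G_{x,\ell}$ are larger than every $G$ of our family whose form $P$ is nonzero there. Since $|P|\le CA\tau$, we obtain
\[
\sum_{x,\ell}|P_{x,\ell}|^2e^{G_{x,\ell}/4}\le CA^{-2}\sum_{x,\ell}|\cT(G_{x,\ell})|^2e^{G_{x,\ell}/4}.
\]
Fix $A$ large, sum \eqref{EW}, and apply Gronwall's inequality. Since $\vp\le C$, this gives $\int e^{F/4}\le C$. The density of $\Omega$ lies in $L^p(\omega_X^2)$ for some $p>1$, so H\"older's inequality yields the bound in $L^{p_0}$. Finally, $\vp$ is bounded by Ko\l odziej's theorem (P1) of Appendix~\ref{SB}.
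\end{proof}

The next lemma uses an auxiliary Monge--Amp\`ere equation, as in \cite{CC}, \cite{GPSS}, \cite{CLWZ}.

\begin{lem}\label{LMax}
There is $i_0$ with the following property. Let $u\in W^{1,2}\cap L^\infty$ satisfy $\Delta u\ge\dv V-g$ weakly, and put
\[
\kappa_i=\sup\{\|V\|_{L^4(E)}+\|g\|_{L^2(E)}\mid\nu(E)\le2^{-i}\}.
\]
If $\nu(u>k)\le2^{-j}$ with $j\ge i_0$, then $\sup u\le k+C\sum_{i\ge j}i\kappa_i$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{EFK}
\|\eta\|^2\le Cm^{1/2}\log(1/m)\|\nabla\eta\|^2
\end{equation}
if $\eta\in W^{1,2}$ vanishes outside a set $E$ of small measure $m=\nu(E)>0$. Solve $\omega_\psi^2=\mu:=m^{-1}1_E\nu$ with $\sup\psi=0$, and fix $p_1\in(1,p_0)$. By H\"older's inequality and (P2), the density of $\mu'=1_{\{\psi<-s\}}\mu$ has $L^{p_1}$ norm at most $Cm^{-1}e^{-cs}$. This is at most $1/4$ for $s=C\log(1/m)$.

Next solve $\omega_{\psi'}^2=4\mu'+c'\omega_X^2$ with $\sup\psi'=0$, where $c'\in[0,1]$ adjusts the mass. By (P1), $|\psi'|\le C$. Since $\omega_{\psi'/2}^2\ge\mu'+\omega_X^2/4$, the comparison principle shows that $\{\psi<\psi'/2-s\}$ has zero volume. Hence $w=\psi-\vp$ satisfies $|w|\le M:=C\log(1/m)$.

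By (P3), $\Delta w\ge2m^{-1/2}1_E-2$ on $X^\circ$. Testing this with $\eta^2e^{w/M}$, where $\eta\in C_c^\infty(X^\circ)$, gives
\[
m^{-1/2}\int_E\eta^2\le CM\|\nabla\eta\|^2+C\|\eta\|^2 .
\]
This extends to $W^{1,2}$ by density, and \eqref{EFK} follows.

Now suppose $\nu(u>k)\le2^{-i}$ and test the inequality for $u$ with $\eta=(u-k)_+$. We obtain $\|\nabla\eta\|^2\le C2^{-i/4}\kappa_i\|\nabla\eta\|+\kappa_i\|\eta\|$. With \eqref{EFK} this gives $\|\eta\|\le C2^{-i/2}i\kappa_i$. Thus $\nu(u>k+2Ci\kappa_i)\le2^{-i-1}$, and we iterate.
\end{proof}

\begin{cor}\label{CMod}
For small $h=|t-s|>0$ we have $\|\vp(t)-\vp(s)\|_{L^\infty}\le Ch^{1/2}\log(1/h)$.
\end{cor}

\begin{proof}
At time $s$, the function $u=\vp(t)-\vp(s)$ satisfies $\Delta u\ge-2$. By \eqref{EBas} and \eqref{EDar}, $\|u\|\le Ch$, so $\nu(u>Ch^{1/2})\le h$. Lemma~\ref{LMax}, with $\kappa_i\le2^{1-i/2}$, bounds $\sup u$. We then exchange $s$ and $t$.
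\end{proof}

\section{Estimates of the scalar curvature}\label{SS}

The purpose of this section is to improve the critical bound $\|f\|\le C$.

\begin{thm}\label{TLog}
We have $\int f^2\log^{12}(2+|f|)\le C$ on $[0,T)$.
\end{thm}

We measure large values of $f$ by $\Theta(k,t)=\int(|f|-k)_+^2$.

\begin{lem}\label{LGeo}
Let $m\ge1$ be an integer, $H=2^mh\le t<T$, and $k\ge H^{-1}\|\vp(t)-\vp(t-H)\|_{L^\infty}$. Then
\[
\Theta(k,t-h)\le Cm\int_0^H\min\{1,x/h\}\,|\cC'(t-x)|\,dx .
\]
\end{lem}

\begin{proof}
Put $c_0=\cC(t-h)$ and
\[
\delta(h)=c_0-\frac1h\int_{t-h}^t\cC=\frac1h\int_0^hx\,|\cC'(t-x)|\,dx .
\]
Let $hv$ be the initial velocity of the geodesic from $\vp(t-h)$ to $\vp(t)$, parametrized by $[0,1]$. We take $f$ and all norms at time $t-h$. The energy $\cK$ of Appendix~\ref{SB} decreases at the rate $\cC$, so Proposition~\ref{PB} gives $\int fv\ge c_0-\delta(h)$. By (P5) and \eqref{EBas}, $\|v\|^2=h^{-2}d(\vp(t-h),\vp(t))^2\le c_0$. Expanding $\|f-v\|^2\ge0$, we find
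\begin{equation}\label{EG}
\|f-v\|^2\le2\delta(h),\qquad d(\vp(t-h),\vp(t))^2\ge h^2(c_0-2\delta(h)).
\end{equation}

Let $\psi^h$ be the geodesic from $\vp(t)$ to $\vp(t-h)$, parametrized by $[0,h]$. The point $\vp(t-h/2)$ is within distance $h\sqrt{c_0}/2$ of both endpoints. The CAT(0) midpoint inequality and \eqref{EG} give
\[
d\big(\vp(t-h/2),\psi^h(h/2)\big)^2\le h^2\delta(h)/2 .
\]
By convexity of the distance, $d(\psi^{h/2}(r),\psi^h(r))\le r\sqrt{2\delta(h)}$ for $r\le h/2$. Applying this to $2h,4h,\dots,H$, we see that $y=\psi^H(h)$ satisfies
\[
d(\vp(t-h),y)\le h\sum_{i=1}^m\sqrt{2\delta(2^ih)} .
\]
Also $|y-\vp(t)|\le kh$ by \eqref{ESup}.

Let $hv'$ be the initial velocity of the geodesic from $\vp(t-h)$ to $y$. Then $|v-v'|\le k$ by \eqref{ESup}. Applying \eqref{EDar} to short initial segments gives $h\|v'\|\le Cd(\vp(t-h),y)$. Consequently
\[
\Theta(k,t-h)\le(\|f-v\|+\|v'\|)^2\le Cm\sum_{i=0}^m\delta(2^ih).
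\]
Summing the geometric series under the integral sign finishes the proof.
\end{proof}

We next approximate $f$ by bounded functions. Fix a smooth even convex function $B_1$ on $(-2,2)$ which vanishes on $[-1,1]$ and tends to infinity at $\pm2$. Put $B(v)=k^2B_1(v/k)$ and
\[
M_{\ve,k}(t)=\min_v\int\big((f-v)^2+\ve|\nabla v|^2+2B(v)\big)\le\cC(t).
\]
We also allow $k=\infty$, in which case $B=0$. Since $f(t)$ is bounded, truncation shows that the minimizer satisfies $\|v\|_{L^\infty}<2k$. It solves
\begin{equation}\label{EEL}
f-v=-\ve\Delta v+B'(v).
\end{equation}
By De Giorgi's theorem and \eqref{ESch}, it is regular in the sense of Appendix~\ref{SA}. The two terms on the right of \eqref{EEL} have nonnegative inner product. Writing $M=M_{\ve,k}$, we thus have
\begin{equation}\label{EM}
\ve^2\|\Delta v\|^2+\|B'(v)\|^2\le\|f-v\|^2\le M,\qquad \Theta(2k,t)\le M .
\end{equation}
For finite $k$, the bound on $\|\Ric\|$ and \eqref{EA3}, \eqref{EA4} imply
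\begin{equation}\label{EV}
\|\nabla v\|_{L^4}^2\le Ck\|\nabla^2v\|,\qquad \|\nabla^2v\|^2\le C(\ve^{-2}M+k^2).
\end{equation}

\begin{lem}\label{LEv}
If $\ve k\le1$, then $M'\le-\|\cD f\|^2+C(\ve^{-2}M+k^2)$ for almost every $t$.
\end{lem}

\begin{proof}
The function $M$ is locally Lipschitz. Its derivative is at most the derivative of the integral with the minimizer $v$ kept fixed. By \eqref{EA5} and \eqref{EA6}, the latter is
\[
-2\int\cD(f-v)\cdot\cD f+2\int\big(f-v-B'(v)+\ve\Delta v\big)\nabla f\cdot\nabla v+\ve\re\int f_{ij}v_{\bar i}v_{\bar j}.
\]
The middle term vanishes by \eqref{EEL}. Hence, also for $k=\infty$,
\begin{equation}\label{EMd}
M'\le-\|\cD f\|^2+C\|\nabla^2v\|^2+C\ve^2\|\nabla v\|_{L^4}^4 .
\end{equation}
It remains to use \eqref{EV}.
\end{proof}

\begin{lem}\label{LSc}
Let $0<\ve\le\ve'$, $\ve k\le1$ and $k'>0$. At every time,
\[
M_{\ve,k}\le C\Theta(k,t)+C\frac{\ve}{\ve'}M_{\ve',k'}+C\frac{\ve'}{\ve}\big(\ve^2\|\cD f\|^2+\ve k\big).
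\]
\end{lem}

\begin{proof}
Put
\[
\lambda=k^2/\ve,\qquad \rho=(1+|\nabla f|^2/\lambda)^{-1/3},\qquad \Gamma=\int\rho|\nabla f|^2,\qquad N=\|\rho\nabla^2f\|.
\]
We have $|\dv(\rho\nabla f)|\le C\rho|\nabla^2f|$. Writing one factor $\nabla f$ in $\Gamma$ as $\nabla(f-w)+\nabla w$ and integrating by parts, we get
\begin{equation}\label{EGam}
\Gamma\le C\|f-w\|N+\|\nabla w\|^2\qquad\text{for all }w\in W^{1,2}.
\end{equation}
In particular $\Gamma\le CN$.

Write $\rho^2=W(|\nabla f|^2)$, and integrate the difference of \eqref{EA1} and \eqref{EA2} against it. The mixed terms cancel, and
\[
\int\rho^2\big(|\nn f|^2-|\cD f|^2-\Ric(\nabla f,\nabla f)\big)
=-\int W'\sum_j\big(|f_{i\bar j}f_{\bar i}|^2-|f_{ij}f_{\bar i}|^2\big)\le\frac23\int\rho^2|\nn f|^2,
\]
because $0\le-xW'(x)\le\frac23W(x)$. Since $\rho^4|\nabla f|^4\le\lambda\rho|\nabla f|^2$, the Ricci term is at most $\|\Ric\|(\lambda\Gamma)^{1/2}\le C(\lambda N)^{1/2}$. It follows that $N^2\le C(\|\cD f\|^2+\lambda^{2/3})$. We now insert the minimizer for $M_{\ve',k'}$ into \eqref{EGam} and obtain
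\begin{equation}\label{EGam2}
\ve\Gamma\le C\frac\ve{\ve'}M_{\ve',k'}+C\ve\ve'N^2
\le C\frac\ve{\ve'}M_{\ve',k'}+C\frac{\ve'}\ve\big(\ve^2\|\cD f\|^2+(\ve k)^{4/3}\big).
\end{equation}

Let $v$ be the minimizer for $M=M_{\ve,k}$, and let $f_k$ be the truncation of $f$ at $\pm k$. Convexity gives $B(v)+B'(v)(f_k-v)\le0$. Testing \eqref{EEL} with $f-v$ and using \eqref{EM}, we get
\[
\tfrac12M\le\ve\int\nabla v\cdot\nabla f+(M\Theta(k,t))^{1/2}.
\]
Young's inequality, applied separately on $\{|\nabla f|^2\le\lambda\}$ and on its complement, shows that for every $\kappa>0$
\[
|\nabla v||\nabla f|\le\kappa\big(|\nabla v|^2+\lambda^{-1}|\nabla v|^4\big)+C_\kappa\rho|\nabla f|^2 .
\]
By \eqref{EV}, $\ve\lambda^{-1}\int|\nabla v|^4\le C(M+\ve^2k^2)$. Choosing $\kappa$ small, we arrive at $M\le C(\Theta(k,t)+\ve\Gamma+\ve^2k^2)$. Together with \eqref{EGam2}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TLog}]
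It suffices to consider $t\in[T/2,T)$. With $\vartheta\in(0,1/2]$ to be chosen, put
\[
\ve_j=\vartheta^j,\qquad h_j=\ve_j^2,\qquad k_j=j^{-16}\ve_j^{-1},\qquad m_j=\lceil j^{1/4}\rceil,
\]
\[
E_j=\cC(t-h_j)-\cC(t),\qquad M_j=\sup_{[t-h_j,t]}M_{\ve_j,k_j}.
\]
We only consider $j\ge j_0$, where $j_0$ is large and independent of $t$. By \eqref{EBas} there is $s_j\in[t-2h_j,t-h_j]$ with $h_j\|\cD f(s_j)\|^2\le E_{j-1}-E_j$. Lemma~\ref{LEv} and Gronwall's inequality on $[s_j,t]$ give
\[
M_j+E_j\le C\big(M_{\ve_j,k_j}(s_j)+\ve_j^2k_j^2\big),
\]
where $C$ does not depend on $\vartheta$. We apply Lemma~\ref{LSc} at $s_j$ with $(\ve',k')=(\ve_{j-1},k_{j-1})$, and then fix $\vartheta$ small. This yields
\begin{equation}\label{ERec}
M_j+E_j\le\tfrac14M_{j-1}+C\big(E_{j-1}-E_j+\Theta(k_j,s_j)+j^{-16}\big).
\end{equation}

Let $H=2^{m_j}(t-s_j)\le h_{j-m_j}$. By Corollary~\ref{CMod},
\[
H^{-1}\|\vp(t)-\vp(t-H)\|_{L^\infty}\le Cj2^{-m_j/2}\ve_j^{-1}\le k_j .
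\]
Hence Lemma~\ref{LGeo} applies, and
\[
\Theta(k_j,s_j)\le Cm_j\sum_{l\ge j-m_j}\min\{1,4^{j-l}\}(E_l-E_{l+1}).
\]
For given $l$, only indices $j\le l+Cl^{1/4}$ occur. Exchanging the sums and summing by parts, we find
\[
\sum_jj^{14}\big(\Theta(k_j,s_j)+E_{j-1}-E_j\big)\le C\sum_ll^{29/2}(E_l-E_{l+1})\le C+C\sum_{l\ge j_0}l^{27/2}E_l .
\]
We multiply \eqref{ERec} by $j^{14}$ and sum. Since $M_j$ and $E_j$ are bounded, we obtain
\[
\sum_jj^{14}(M_j+E_j)\le C+\tfrac12\sum_jj^{14}M_j+C\sum_jj^{27/2}E_j .
\]
All sums are finite, because regularity on $[0,t]$ gives $M_j+E_j=O(\ve_j)$ for fixed $t$. We can therefore absorb the last two sums, and $M_j\le Cj^{-14}$ uniformly in $t$. By \eqref{EM},
\[
\int_{\{|f|>2\vartheta^{-j}\}}f^2\le4\Theta(2k_j,t)\le Cj^{-14}.
\]
Multiplying by $j^{12}$ and summing proves the theorem.
\end{proof}

\section{Estimates of the metric}\label{SM}

We shall use the following elementary observation. If $\int y^2\log^{12}(2+y)\le C$ and $|V|^2+|g|\le Cy$, then $\kappa_i\le Ci^{-3}$ in Lemma~\ref{LMax}. In particular $\sum_ii\kappa_i$ converges.

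For large $A$ we have $\Delta(\pm F-A\vp)\ge-|S|-2A$. Moreover, $\int e^{-F}=1$ and $\int e^{F/4}\le C$. Hence Lemma~\ref{LMax} and Theorem~\ref{TLog} give
\begin{equation}\label{EF}
|F|\le C .
\end{equation}
In this section $p=|\nabla F|^2$.

\begin{lem}\label{LMey}
There is $\kappa>0$ such that, for every smooth $W:[0,\infty)\to[1,\infty)$ with $0\le xW'(x)\le\kappa W(x)$,
\[
\int(p+\tau)^2W(p+\tau)\le C\int(1+S^2)W(1+|S|).
\]
\end{lem}

\begin{proof}
The Chern--Lu inequality for the smooth metric $\omega_X$ gives $\Delta\log\tau\ge-|\Ric|-C\tau$ on $X^\circ$. For large $A$, the function $U=\tau e^{-A\vp}$, which is comparable to $\tau$, thus satisfies
\begin{equation}\label{ECL}
\Delta U\ge|\nabla U|^2/U+cU^2-(|\Ric|+C)U .
\end{equation}
At each time $U$ is bounded, so the cutoffs of Appendix~\ref{SA} show that $|\nabla U|^2/U$ is integrable. Put $Z^2=|\nabla^2F|^2+|\nabla U|^2/U$, $w=W(p+U)$ and $\langle u\rangle=\int uw$. Then $|\nabla w|\le C\kappa wZ(p+U)^{-1/2}$.

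Integrating \eqref{ECL} against $w$ gives
\[
\langle|\nabla U|^2/U+U^2\rangle\le C\langle|\Ric|^2+1\rangle+C\kappa\langle Z^2\rangle .
\]
We have $|\nn F|\le|\Ric|+CU$, and \eqref{EA1}, \eqref{EA2} give
\[
\langle|\cD F|^2\rangle\le\langle|\nn F|^2+|\Ric|p\rangle+C\kappa\langle Z^2\rangle .
\]
By \eqref{EF}, $\langle p^2\rangle=-\int F\dv(wp\nabla F)\le C\langle pZ\rangle$, so $\langle p^2\rangle\le C\langle Z^2\rangle$. For small $\kappa$ these estimates combine to
\[
\langle Z^2+U^2+p^2\rangle\le C\langle|\Ric|^2+1\rangle .
\]

To estimate the right-hand side, we use
\[
\tfrac12(S^2-|\Ric|^2)\nu=\Ric\wedge\Ric=\theta\wedge\theta-\ddb F\wedge(\theta+\Ric).
\]
Here $|\theta\wedge\theta|\le C\nu$ by \eqref{EF}. Integrating the last term by parts against $w$ gives
\[
\langle|\Ric|^2\rangle\le C\langle S^2+1\rangle+C\kappa\langle Z^2+U^2\rangle .
\]
Hence $\langle(p+U)^2\rangle\le C_1\langle S^2+1\rangle$ for small $\kappa$. The part of the right-hand side where $(p+U)^2\ge2C_1(S^2+1)$ can be absorbed. On the complement, $w\le CW(1+|S|)$.
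\end{proof}

Taking $W=\log^{12}(A+x)$ with $A$ large, we obtain from Theorem~\ref{TLog} that
\begin{equation}\label{EpL}
\int(p+\tau)^2\log^{12}(2+p+\tau)\le C .
\end{equation}

\begin{prop}\label{PEq}
There is $\Lambda$ such that $\Lambda^{-1}\omega_\beta\le\omega_\vp\le\Lambda\omega_\beta$ on $[0,T)$.
\end{prop}

\begin{proof}
In an adapted chart, let $\xi$ be one of the forms $\xi_j$. If the chart does not meet $D$, we also allow constant linear combinations. The function $h=|\xi|^2$ is single-valued, and Bochner's formula reads $\Delta h=|\nabla\xi|^2+\Ric(\xi,\xi)$. As in the integral method of \cite{CH12}, we insert $\Ric=\theta-\ddb F$ and move one derivative off $F$. This produces a divergence and a term bounded by $C(ph)^{1/2}|\nabla\xi|$. Thus
\begin{equation}\label{Eh}
\Delta h\ge\tfrac12|\nabla\xi|^2+\dv V-C(p+\tau)h,\qquad |V|\le Chp^{1/2}.
\end{equation}
At each time $h$, $p$ and $\tau$ are bounded. The cutoffs of Appendix~\ref{SA} show that $\nabla\xi\in L^2_{\rm loc}$ and that \eqref{Eh} holds weakly across $D$.

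We patch the functions $|\xi_1|^2+|\xi_2|^2$ by a smooth partition of unity. The result $\tilde h$ is comparable to $\tr_{\omega_\vp}\omega_\beta$, and $\int\tilde h\le C\int_X\omega_{\vp(0)}\wedge\omega_\vp=C$. For a smooth cutoff $\chi$ we have
\[
\Delta(\chi h)=\chi\Delta h+2\dv(h\nabla\chi)-h\Delta\chi,\qquad |\nabla\chi|^2+|\Delta\chi|\le C\tau .
\]
Hence $u=\tilde h/\sup\tilde h$ satisfies $\Delta u\ge\dv V'-g$ with $|V'|^2+|g|\le C(p+\tau)$. Since $\sup u=1$, Lemma~\ref{LMax} and \eqref{EpL} imply $\nu(u>1/2)\ge c>0$. Therefore $\sup\tilde h\le C$. Together with \eqref{EF}, this gives both bounds.
\end{proof}

\begin{prop}\label{PLr}
There is $r>2$ such that $\|S\|_{L^r}+\|p\|_{L^r}\le C$.
\end{prop}

\begin{proof}
By Proposition~\ref{PEq}, the Sobolev inequality $\|\eta\|_{L^4}\le C(\|\nabla\eta\|+\|\eta\|)$ holds uniformly. Let $v$ be regular. Integration by parts gives
\[
\Big|\int\Ric(\nabla v,\nabla v)\Big|\le C\|\nabla v\|^2+C\|p^{1/2}\nabla v\|\,\|\nabla^2v\| .
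\]
By \eqref{EpL}, $\|p^{1/2}\nabla v\|\le\kappa\|\nabla v\|_{L^4}+C_\kappa\|\nabla v\|$ for every $\kappa>0$. Also $\|\nabla v\|^2\le\|v\|\|\Delta v\|$. So the Ricci term is at most $\frac12\|\nabla^2v\|^2+C\|v\|^2$, and \eqref{EA3} yields
\begin{equation}\label{EGar}
\|\nabla v\|_{L^4}+\|\nabla^2v\|\le C\big(\min\{\|\Delta v\|,\|\cD v\|\}+\|v\|\big).
\end{equation}

We now repeat the iteration of Section~\ref{SS} with $k=\infty$ and $\ve\le1$. The minimizer satisfies $\|v\|+\ve\|\Delta v\|\le C$. By \eqref{EM}, \eqref{EMd} and \eqref{EGar},
\[
M_{\ve,\infty}'\le-\|\cD f\|^2+C(\ve^{-2}M_{\ve,\infty}+1).
\]
Next, $\|\nabla f\|^2\le2\|f-w\|\|\Delta f\|+\|\nabla w\|^2$ for all $w\in W^{1,2}$. Applying \eqref{EGar} to $f$, we get
\[
M_{\ve,\infty}\le\ve\|\nabla f\|^2\le C\frac\ve{\ve'}M_{\ve',\infty}+C\ve\ve'\big(\|\cD f\|^2+1\big).
\]
Define $M_j$ and $E_j$ as before, with $k_j=\infty$ and a new small $\vartheta$. The derivation of \eqref{ERec} now gives
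\[
M_j+E_j\le\tfrac14M_{j-1}+C(E_{j-1}-E_j)+Ch_j .
\]
Thus $M_j+(1+C)E_j$ decays geometrically, and $M_j\le C\ve_j^a$ for some $a\in(0,1)$, uniformly in $t\ge T/2$. The corresponding minimizer satisfies $\|v\|_{L^4}^4\le C\ve_j^{-2}$. Hence
\[
\Theta(\ve_j^{-2},t)\le2\|f-v\|^2+2\ve_j^4\|v\|_{L^4}^4\le C\ve_j^a .
\]
This bounds $f$ in $L^r$ for $2<r<2+a/2$. For $r$ close to $2$, Lemma~\ref{LMey} with $W=(1+x)^{r-2}$ bounds $p$ in $L^r$.
\end{proof}

The last estimate is of Evans--Krylov type; see \cite{CW16} for the case of a smooth divisor.

\begin{prop}\label{PEK}
For every sufficiently small $\gamma>0$ there is $C$ such that $\|\vp(t)\|_{C^{2,\gamma}}\le C$ whenever $\vp(t)\in C^{2,\gamma}$.
\end{prop}

\begin{proof}
By Proposition~\ref{PLr} and Morrey's inequality in the coordinates $\zeta_j$, the function $F$ is bounded in $C^\gamma$. Fix $x_0\in X$ and an adapted chart centered at $x_0$. Let $B_R$ denote the balls of the flat model with center $x_0$. Let $\mathsf N$ be the matrix of inner products of $\xi_1,\xi_2$, which represents the inverse of $\omega_\vp$. Its determinant is $e^{-F}$ times a smooth positive function. We call a constant Hermitian matrix admissible if $x_0\notin D$, or if it is diagonal. For admissible $\mathsf A\ge0$, the function $h_{\mathsf A}=\tr(\mathsf{AN})$ is a sum of functions satisfying \eqref{Eh}.

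\emph{Step 1.} We find a ball on which $\mathsf N$ has small oscillation. Let $\eta>0$, and write $o(1)$ for quantities which tend to zero with $\eta$, uniformly in $t$. Fix a large $C_1$ and consider admissible matrices with $0\le\mathsf A\le C_1$. The quantities $\sup_{B_R}h_{\mathsf A}$ are bounded and monotone in $R$. The pigeonhole principle, applied to a finite $\eta$-net of such matrices, gives $R\in[R_0(\eta),\eta]$ with
\[
\sup_{B_{4R}}h_{\mathsf A}-\sup_{B_R}h_{\mathsf A}\le C\eta\quad\text{for all these }\mathsf A .
\]
Here $R_0(\eta)>0$ does not depend on $t$.

We apply the weak Harnack inequality \cite[Theorem 8.18]{GT} to $u_{\mathsf A}=\sup_{B_{4R}}h_{\mathsf A}-h_{\mathsf A}$. The data in \eqref{Eh} are bounded in $L^{2r}$ and $L^r$, where $2r>4$. Hence
\begin{equation}\label{EHar}
R^{-4}\int_{B_{2R}}u_{\mathsf A}=o(1).
\end{equation}
Next test \eqref{Eh} with a cutoff $\chi$ for $B_R\subset B_{2R}$ depending on $\sum_j|z_j|^{2\beta_j}$. Since $|\Delta\chi|\le CR^{-2}$, \eqref{EHar} gives $R^{-2}\int_{B_R}|\nabla\xi_j|^2=o(1)$.

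By Poincar\'e's inequality, the single-valued entries of $\mathsf N$ are close to their averages in the mean square sense. If $\{z_1=0\}\subset D$, then $\mathsf N_{12}$ has monodromy $e^{\pm2\pi i\beta_1}\ne1$ along the circles around this divisor. Integrating along these circles gives $\int_{B_R}|\mathsf N_{12}|^2\le CR^2\int_{B_R}|d\mathsf N_{12}|^2$. So in all cases there is an admissible $\bar{\mathsf N}$, with $C^{-1}\le\bar{\mathsf N}\le C$, such that
\[
R^{-4}\int_{B_R}|\mathsf N-\bar{\mathsf N}|^2=o(1).
\]
Since $\det\mathsf N$ is uniformly H\"older continuous, $\det(\bar{\mathsf N}^{-1}\mathsf N)=1+o(1)$ everywhere on $B_R\setminus D$. By \eqref{EHar} with $\mathsf A=\bar{\mathsf N}^{-1}$, we also have $\tr(\bar{\mathsf N}^{-1}\mathsf N)\le2+o(1)$ there. Hence both eigenvalues of $\bar{\mathsf N}^{-1}\mathsf N$ are $1+o(1)$.

\emph{Step 2.} Let $\bar\omega$ be the flat metric defined by $\bar{\mathsf N}$. It is the model metric after a bounded linear change of coordinates. Write $\omega_\vp=\ddb\psi$ with $\psi$ uniformly bounded. Expanding the logarithm of the determinant gives
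\[
\Delta_{\bar\omega}\psi=2+\log(\omega_\vp^2/\bar\omega^2)+Q,
\]
where $Q$ is at least quadratic in the coefficients of $\omega_\vp-\bar\omega$. On the largest $\bar\omega$-ball about $x_0$ inside $B_R$, let $d_x$ be the distance to the boundary, and put
\[
|w|^*=\sup_xd_x^2|w(x)|+\sup_{x\ne y}\min\{d_x,d_y\}^{2+\gamma}\frac{|w(x)-w(y)|}{\operatorname{dist}(x,y)^\gamma}.
\]
The scale invariant Schauder estimate \cite[Corollary 1.1 and the remark after it]{GS} states that
\[
\sup_xd_x|\nabla\psi|+|\ddb\psi|^*\le C\big(\|\psi\|_{L^\infty}+|\Delta_{\bar\omega}\psi|^*\big),
\]
with $C$ independent of $R$. By Step 1, $|Q|^*\le o(1)|\ddb\psi|^*+C$. The norm $|\ddb\psi|^*$ is finite by assumption, so it can be absorbed once $\eta$ is fixed small. This bounds $\vp$ in $C^{2,\gamma}$ on a ball about $x_0$ which does not depend on $t$. Finitely many such balls cover $X$.
\end{proof}

\section{Proof of main results}\label{SP}

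\begin{proof}[Proof of Theorem~\ref{TL}]
After lowering the exponent, Proposition~\ref{PEx} applies to $\vp_0$. By Proposition~\ref{PUn}, the local solutions fit together to a unique maximal solution. The existence time in Proposition~\ref{PEx} is uniform for the initial values $\vp(s)$ with $s\le T'<T$. Restarting at such times gives smoothness of $\vp$ and $F$ in $t$.

On $X^\circ$, the two equations in \eqref{EC} are elliptic equations for $\vp$ and $F$. All their time derivatives lie in $C^{2,\gamma}$, so the interior Schauder estimates give smoothness by induction. This proves (i). Part (ii) is contained in Proposition~\ref{PA2}. Under the hypothesis of (iii), the existence time is uniform for all $s$ near $T$, which contradicts maximality if $T<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TG}]
Suppose $T<\infty$. After moving the initial time forward, Sections~\ref{SV}--\ref{SM} apply. Let $\Lambda$ be given by Proposition~\ref{PEq}. Choose $\gamma<\alpha_0(\Lambda)$ so small that $\vp(0)\in C^{2,\gamma}$ and Proposition~\ref{PEK} holds.

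Let $J$ be the interval of those $t<T$ for which $\vp(s)\in C^{2,\gamma}$ for all $s\le t$. By the uniform bound in Proposition~\ref{PEK}, $J$ is closed in $[0,T)$. If $t\in J$, then $F(t)$ is Lipschitz. So Proposition~\ref{PEx} applies to $\vp(t)$ with $\alpha=\gamma$, and uniqueness shows that $J$ is open. Hence $J=[0,T)$, and $\vp$ is bounded in $C^{2,\gamma}$ on $[0,T)$. This contradicts Theorem~\ref{TL}(iii).
\end{proof}

\appendix
\section{Integration by parts for cone metrics}\label{SA}

Subscripts denote covariant derivatives in a unitary frame. We write $\nabla u\cdot\nabla v=\re u_iv_{\bar i}$, and $|\nabla^2v|^2=|\cD v|^2+|\nn v|^2$. A dot between tensors denotes the real part of their Hermitian product. The divergence is normalized by $\dv\nabla=\Delta$. A function is called \emph{regular} if it is smooth on $X^\circ$ and belongs to $C^{2,\alpha}$ for some $\alpha$.

In the coordinates $\zeta_j$, the set $D$ is a union of subspaces of real codimension two. Hence there are $\chi_k\in C_c^\infty(X^\circ)$ with $0\le\chi_k\le1$, $\chi_k\to1$ on $X^\circ$, and $\|\nabla\chi_k\|\to0$. Consequently $C_c^\infty(X^\circ)$ is dense in $W^{1,2}$. Also, $\int\dv V=0$ for every $C^1$ vector field $V\in L^2$ on $X^\circ$ with $\dv V\in L^1$.

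Commuting derivatives on $X^\circ$ gives
\begin{align}
\re\big[(v_{i\bar j}u_{\bar i})_j-(\Delta v\,u_{\bar i})_i\big]&=\nn u\cdot\nn v-\Delta u\Delta v,\label{EA1}\\
\re\big[(v_{ij}u_{\bar i})_{\bar j}-(\Delta v\,u_{\bar i})_i\big]&=\cD u\cdot\cD v-\Delta u\Delta v+\Ric(\nabla u,\nabla v).\label{EA2}
\end{align}

\begin{prop}\label{PA1}
Let $\vp$, $F$, $u$ and $v$ be regular. Then $\cD v\in L^2$. The identities \eqref{EA1}, \eqref{EA2} may be integrated by parts against any bounded weight in $W^{1,2}\cap C^1(X^\circ)$. Moreover,
\begin{gather}
\|\nn v\|=\|\Delta v\|,\qquad \|\cD v\|^2=\|\Delta v\|^2-\int\Ric(\nabla v,\nabla v),\label{EA3}\\
\|\nabla v\|_{L^4}^2\le C(n)\|v\|_{L^\infty}\|\nabla^2v\|.\label{EA4}
\end{gather}
If $n=2$, then $\|\Ric\|^2=\|S\|^2-2\int_X\theta\wedge\theta$.
\end{prop}

\begin{proof}
The quantities $\nabla v$, $\nn v$ and $\Ric$ are bounded. Integrating \eqref{EA2} with $u=v$ against $\chi_k^2$ gives $\|\chi_k\cD v\|^2\le C+C\|\nabla\chi_k\|\|\chi_k\cD v\|$. So $\cD v\in L^2$, and the divergence theorem above applies to all the fields in question. This gives \eqref{EA3}. The inequality \eqref{EA4} follows from $\int|\nabla v|^4=-\int v\dv(|\nabla v|^2\nabla v)$. The last assertion follows from $\int_X\Ric\wedge\Ric=\int_X\theta\wedge\theta$.
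\end{proof}

\begin{prop}\label{PA2}
Let $\vp$ be a solution with the regularity in Theorem~\ref{TL}{\rm(i)}, and let $f=\vp_t$. For regular functions $u$ and $v$, with $v$ independent of $t$,
\begin{gather}
\int u\,(f_t-|\nabla f|^2)=-\int\cD u\cdot\cD f,\label{EA5}\\
\frac d{dt}\int|\nabla v|^2=2\int\Delta v\,\nabla f\cdot\nabla v+\re\int f_{ij}v_{\bar i}v_{\bar j}.\label{EA6}
\end{gather}
In particular $\cC'=-2\|\cD f\|^2$.
\end{prop}

\begin{proof}
We have $\partial_t\omega_\vp^n=\Delta f\,\omega_\vp^n$ and $f_t=-\Delta^2f-\Ric\cdot\nn f$. Here $\Delta f=F_t$ is regular. By the Bianchi identity and $\nabla S=\nabla f$, the left-hand side of \eqref{EA5} equals $-\int\Delta u\Delta f+\int\Ric(\nabla u,\nabla f)$. Now \eqref{EA2} gives \eqref{EA5}, and the choice $u=f$ gives the formula for $\cC'$.

The left-hand side of \eqref{EA6} is $\int(\Delta f|\nabla v|^2-f_{i\bar j}v_{\bar i}v_j)$. We integrate by parts once in each index of $v_{j\bar j}$ and add the results. This gives
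\[
-2\int\Delta v\,f_iv_{\bar i}=\int\big(f_{ij}v_{\bar i}v_{\bar j}+f_{i\bar j}v_{\bar i}v_j+f_i(|\nabla v|^2)_{\bar i}\big).
\]
One more integration by parts in the last term proves \eqref{EA6}.
\end{proof}

\section{Facts from pluripotential theory}\label{SB}

Here $n=2$, and all potentials are bounded and $\omega_X$-plurisubharmonic. Elements of $\cH^\alpha$ are such potentials, and Bedford--Taylor products put no mass on $D$. We use the following known results; \cite{GZ} is a general reference.
\begin{enumerate}
\item[(P1)] Let $\mu$ be a probability measure with density in $L^p(\omega_X^2)$, $p>1$. Then $\omega_\psi^2=\mu$ has a solution, unique up to a constant. Its oscillation is bounded in terms of $p$ and the $L^p$ norm \cite{Ko}.
\item[(P2)] If $\sup\psi=0$, then $\int_{\{\psi<-s\}}\omega_X^2\le Ce^{-cs}$. The comparison principle $\int_{\{u<v\}}\omega_v^2\le\int_{\{u<v\}}\omega_u^2$ holds.
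\item[(P3)] If $\omega_v^2=g\,\omega_u^2$, then $\omega_u\wedge\omega_v\ge g^{1/2}\omega_u^2$ \cite{Di}.
\item[(P4)] The completion of the space of K\"ahler potentials in the Mabuchi distance $d$ is a CAT(0) space \cite{Da17}. By \cite[Theorem 5.5 and its proof]{Da15},
\begin{equation}\label{EDar}
C^{-1}\int_X(u-v)^2(\omega_u^2+\omega_v^2)\le d(u,v)^2\le\int_X(v-u)_+^2\omega_u^2+\int_X(u-v)_+^2\omega_v^2 .
\end{equation}
The geodesic $(\psi_r)_{0\le r\le1}$ between two potentials is the upper envelope of the subgeodesics, and it is pointwise convex in $r$. Hence two geodesics satisfy
\begin{equation}\label{ESup}
\|\psi_r-\psi_r'\|_{L^\infty}\le(1-r)\|\psi_0-\psi_0'\|_{L^\infty}+r\|\psi_1-\psi_1'\|_{L^\infty}.
\end{equation}
\item[(P5)] If $\omega_{\psi_0}^2$ and $\omega_{\psi_1}^2$ have finite entropy, then $d(\psi_0,\psi_1)^2=\int_X\dot\psi_0^2\,\omega_{\psi_0}^2$ \cite{DL}.
\end{enumerate}

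Put $\mathcal I(u)=\frac13\int_Xu(\omega_X^2+\omega_X\wedge\omega_u+\omega_u^2)$. The logarithmic Mabuchi energy is
\[
\cK(u)=\Ent(\omega_u^2\,|\,\Omega)-\int_Xu\,\theta\wedge(\omega_X+\omega_u)+\bar S\,\mathcal I(u),
\]
where $\Ent$ denotes relative entropy. Along \eqref{EC} its derivative is $-\cC$.

The functional $\cK$ is convex along geodesics. Indeed, by the Poincar\'e--Lelong formula it is the sum of the usual Mabuchi energy, of $2\pi\sum_j(1-\beta_j)\int_{D_j}u(\omega_X+\omega_u)$, and of an affine function of $\mathcal I$. The first term is convex by \cite{BB}, \cite{BDL}. The second is convex because a geodesic restricts to a subgeodesic on $D_j$. The third is affine along geodesics.

For smooth metrics the next inequality is found in \cite{BB}. To avoid any regularity of the geodesic we use its entropy bound, as is done in \cite{DL}.

\begin{prop}\label{PB}
Let $u,v\in\cH^\alpha$, and assume that $F=\log(\omega_u^2/\Omega)\in C^{2,\alpha}$. If $\psi_r$ is the geodesic from $u$ to $v$, then
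\[
\cK(v)-\cK(u)\ge-\int_X\big(S(\omega_u)-\bar S\big)\dot\psi_0\,\omega_u^2 .
\]
\end{prop}

\begin{proof}
The current $\Ric=\theta-\ddb F$ lies between $-C\omega_u$ and $C\omega_u$. So it is a difference of closed positive currents with bounded potentials. Integration by parts gives
\begin{equation}\label{EK}
\cK(\psi_r)-\cK(u)=\Ent(\omega_{\psi_r}^2\,|\,\omega_u^2)-\int_X(\psi_r-u)\Ric\wedge(\omega_u+\omega_{\psi_r})+\bar S\big(\mathcal I(\psi_r)-\mathcal I(u)\big).
\end{equation}
By convexity the left-hand side is at most $r(\cK(v)-\cK(u))$. The last two terms are $O(r)$ by \eqref{ESup}. Thus the entropy tends to zero with $r$, and Pinsker's inequality gives $\omega_{\psi_r}^2\to\omega_u^2$ in total variation. By (P3) and equality of the total masses, $\omega_u\wedge\omega_{\psi_r}\to\omega_u^2$ in total variation as well.

The quotients $g_r=(\psi_r-u)/r$ are uniformly bounded and converge pointwise to $\dot\psi_0$. It follows that $(\mathcal I(\psi_r)-\mathcal I(u))/r\to\int_X\dot\psi_0\,\omega_u^2$. The measures $\Ric\wedge\omega_{\psi_r}$ converge weakly to $\Ric\wedge\omega_u=\frac12S\omega_u^2$. For every continuous $g$,
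\[
\Big|\int_X(g_r-g)\Ric\wedge\omega_{\psi_r}\Big|\le C\int_X|g_r-g|\,\omega_u\wedge\omega_{\psi_r}\longrightarrow C\int_X|\dot\psi_0-g|\,\omega_u^2 ,
\]
and the limit can be made arbitrarily small. Hence $\int_Xg_r\Ric\wedge(\omega_u+\omega_{\psi_r})\to\int_X\dot\psi_0S\,\omega_u^2$. We drop the nonnegative entropy in \eqref{EK}, divide by $r$, and let $r\to0$.
\end{proof}

\end{document}
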